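\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
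\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hX}{\hat{X}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hN}{\hat{N}}
\newcommand{\hsigma}{\hat{\sigma}}
\newcommand{\htau}{\hat{\tau}}
\newcommand{\hSigma}{\hat{\Sigma}}
\DeclareMathOperator{\Coh}{\mathbf{Coh}}
\DeclareMathOperator{\Qcoh}{\mathbf{QCoh}}
\DeclareMathOperator{\Indcoh}{\mathbf{IndCoh}}
\DeclareMathOperator{\perf}{\mathbf{Perf}}
\DeclareMathOperator{\Sh}{\mathbf{Sh}}
\DeclareMathOperator{\Mod}{\mathbf{Mod}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\musupp}{SS}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\lSh}{\Sh^{\diamondsuit}}
\newcommand{\wSh}{\Sh^{w}}
\newcommand{\cSh}{\Sh^{c}}
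\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The nonequivariant coherent-constructible correspondence for spherical stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kuwagaki identified the ind-coherent sheaves on a toric stack with the sheaves on a real torus whose microsupport lies in a Lagrangian determined by the fan. We extend this theorem to all spherical varieties and to the analogous class of spherical stacks, without assuming smoothness or completeness. The sheaves take values in a coefficient category that depends only on the open orbit, and the colored fan enters only through microlocal conditions. For horospherical varieties, the colors require certain microlocal stalks to descend to a smaller flag variety.
\end{abstract}

\section{Introduction}

Homological mirror symmetry compares coherent sheaves on a variety with a Fukaya category of its mirror. The mirror of a toric variety is the cotangent bundle of a real torus with a stop, and its wrapped Fukaya category can be expressed in microlocal sheaf theory \cite{KS,Nad,GPS}. The resulting sheaf-theoretic form of mirror symmetry is the coherent-constructible correspondence. It goes back to Bondal \cite{Bon} and was formulated by Fang--Liu--Treumann--Zaslow \cite{FLTZ,FLTZ2,Tr}. Kuwagaki \cite{Kuw} proved it in the form
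\begin{equation}\label{eq:toric}
\Indcoh\cX_{\hSigma,\beta}\simeq\lSh_{\Lambda_{\hSigma,\beta}}(T^n)
\end{equation}
for a class of toric stacks containing all toric varieties and toric orbifolds.

Later work has kept the geometry toric, at least fiberwise. Zhou \cite{Zh} and Shende \cite{She} gave other proofs in smooth cases. Bai--Hu \cite{BH} constructed a symmetric monoidal version over the sphere spectrum for smooth projective fans. Following a proposal of Harder--Katzarkov \cite{HK}, Hu--Suh \cite{HS} extended \eqref{eq:toric} to principal toric fibrations, using sheaves on $T^n$ with values in the derived category of the base. Vaintrob \cite{Va} related the correspondence to quasi-coherent sheaves in logarithmic geometry.

In this paper, we replace the algebraic torus by an arbitrary connected reductive group $G$ over $\bC$. A normal $G$-variety is \emph{spherical} if a Borel subgroup has an open orbit on it. Examples are toric varieties, cones over flag varieties, determinantal varieties, normal reductive monoids, and normal equivariant embeddings of symmetric spaces. The spherical varieties with a given open orbit are classified by \emph{colored fans} \cite{Kn}. We show that their derived categories are cut out of a single category of sheaves on a torus by microlocal conditions read off from the colored fan.

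Let $\hX$ be a spherical variety with open orbit $G/\hat H$, weight lattice $\hM$, valuation cone $\hat V$, and colored fan $\hSigma$. Let $G_\beta\subset G$ be a closed central subgroup acting faithfully on $\hX$. Put $H:=\hat HG_\beta$. We write $M\subset\hM$ for the weight lattice of $G/H$, $n$ for its rank, $\beta\colon\hN\to N$ for the dual of the inclusion, and $V\subset N_\bR$ for the valuation cone of $G/H$. We always assume the following, which is automatic if $G_\beta$ is finite.

\begin{condition}\label{condition}
The map $\beta_\bR$ is injective on each cone of $\hSigma$ and on the set $\bigcup_{\hsigma\in\hSigma}(\hsigma\cap\hat V)$.
\end{condition}

We call $\cX:=[\hX/G_\beta]$ a \emph{spherical stack}. When $G$ is a torus, Condition \ref{condition} is \cite[Condition 1.1]{Kuw}, and we obtain exactly the stacks in \eqref{eq:toric}. Let $\Sigma$ be the colored fan formed by the cones $\sigma:=\beta_\bR(\hsigma)$. It is always understood to come with its lift $\hSigma$. The faces of the cones $\sigma\cap V$ form an ordinary stacky fan, and $\Lambda_\Sigma$ denotes the Fang--Liu--Treumann--Zaslow Lagrangian of that fan.

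The coefficients come from the simple complete toroidal embedding $Y$ of $G/HN_G(H)^\circ$. This is a point in the toric case, a flag variety in the horospherical case, and the wonderful compactification of $G/H$ whenever that exists. In Section \ref{sec:ccc} we define a category $\Sh(T^n;Y)$ of sheaves on $T^n:=M_\bR/M$ with twisted coefficients in $\Qcoh Y$. It depends only on $G/H$. We use three full subcategories of it:
\begin{enumerate}
\item $\lSh_\Sigma(T^n;Y)$: the sheaves with microsupport in $\Lambda_\Sigma$ which satisfy one further microlocal condition for each cone carrying a color (Definition \ref{def:colored}),
\item $\wSh_\Sigma(T^n;Y)$: the compact objects of $\lSh_\Sigma(T^n;Y)$,
\item $\cSh_\Sigma(T^n;Y)$: the objects of $\lSh_\Sigma(T^n;Y)$ with all stalks in $\Coh Y$.
\end{enumerate}
Let $\perf_c\cX$ be the category of perfect complexes with proper support.

\begin{theorem}[Theorem \ref{main}, Corollary \ref{perfect}]\label{thm:small}
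For every spherical stack $\cX$, there are equivalences of $\infty$-categories
\begin{equation}
\Coh\cX\simeq\wSh_\Sigma(T^n;Y),\qquad \perf_c\cX\simeq\cSh_\Sigma(T^n;Y).
\end{equation}
The subcategories $\wSh_\Sigma(T^n;Y)$ and $\cSh_\Sigma(T^n;Y)$ coincide if and only if $\cX$ is smooth and complete.
\end{theorem}

Both equivalences come from the following one.

\begin{theorem}[Theorem \ref{main}]\label{thm:large}
For every spherical stack $\cX$, there is an equivalence of $\infty$-categories
\begin{equation}
\Indcoh\cX\simeq\lSh_\Sigma(T^n;Y)
\end{equation}
which takes the $!$-tensor product to the convolution product.
\end{theorem}

If $G$ is a torus, then $Y$ is a point and there are no colors. In that case these statements specialize to \cite[Theorems 1.2 and 1.3]{Kuw}, with the completeness assumption removed from the description of constructible sheaves. The spherical varieties that are principal toric fibrations over flag varieties are the toroidal horospherical ones, and for these the equivalence in Theorem \ref{thm:large} is an instance of \cite{HS}.

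Suppose that $G/H$ is horospherical, so that $V=N_\bR$ and $Y=G/P$. The colors are the Schubert divisors $D$ of $Y$, and each has an image $\rho(D)\in N$. Let $\cD_\sigma$ be the set of colors of $\sigma$. Let $G/P\to G/P_\sigma$ be the projection to the flag variety whose Picard group is spanned by the colors not in $\cD_\sigma$. The colored condition can then be tested pointwise.

\begin{theorem}[Theorem \ref{horo}]\label{thm:horo}
If $\cX$ is horospherical, then $\Indcoh\cX$ is equivalent to the category of $F\in\Sh(T^n;G/P)$ with $\musupp(F)\subset\Lambda_\Sigma$ and the following property. For every $\sigma\in\Sigma$ and every generic point $(y,-v)\in\Lambda_\Sigma$ with $v\in\Int\sigma$, the twisted microlocal stalk
\begin{equation}
\mu_{y,-v}(F)\otimes\cO\Big(\sum_{D\in\cD_\sigma}\la y,\rho(D)\ra D\Big)\in\Qcoh(G/P)
\end{equation}
is pulled back from $G/P_\sigma$.
\end{theorem}

These results are relative to $Y$, in the same way that the classification by colored fans is relative to $G/H$. We do not construct a mirror of $Y$ itself. Some coefficients are unavoidable on a torus of dimension $n$ (Remark \ref{necessary}). We obtain the pointwise form of the colored condition only in the horospherical case.

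The toric theorem \eqref{eq:toric} is an input to our proof. A toroidal spherical stack is a base change to $Y$ of the torus quotient of a toric stack, and this settles the case without colors. In general we take a toroidal resolution $h\colon\cX'\to\cX$ and determine the image of the fully faithful functor $h^!$. The main point is that membership in this image can be tested on the exceptional divisors themselves, with no reference to their infinitesimal neighborhoods (Proposition \ref{descent}). Restriction to such a divisor is mirror to convolution with an explicit polyhedral sheaf. The idea of controlling the neighborhoods by a cohomology vanishing comes from Efimov's work on the Bondal--Orlov localization conjecture \cite[Section 8]{Ef}. Lank \cite{La} has developed it to prove that conjecture for singularities of klt type. We give a direct proof of the statement that we need.

Sections \ref{sec:indcoh}--\ref{sec:toric} collect preliminaries on ind-coherent sheaves, spherical stacks, and the toric correspondence. Section \ref{sec:ccc} formulates the correspondence, and Section \ref{sec:toroidal} proves it in the toroidal case. Section \ref{sec:descent} contains the descent argument, which Section \ref{sec:general} applies to the general case. Section \ref{sec:horo} treats the horospherical case.

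\section{Preliminaries on ind-coherent sheaves}\label{sec:indcoh}

Categories are $\bC$-linear stable $\infty$-categories, functors are derived, and $\hom$ denotes the mapping complex. A functor is \emph{continuous} if it preserves colimits. For a set $S$ of objects, $\la S\ra$ is the smallest full stable subcategory that contains $S$ and is closed under colimits.

Our stacks are quotients of schemes of finite type by diagonalizable groups. We use the following facts from \cite{Gai,DG}. The category $\Indcoh\cX$ is compactly generated, with compact objects $\Coh\cX$. It agrees with $\Qcoh\cX$ on objects bounded below, and on all objects if $\cX$ is smooth. A representable morphism $h$ gives continuous functors $h_*$ and $h^!$ on ind-coherent sheaves, and they commute with tensoring by perfect complexes from the target. The functor $h^!$ preserves the $!$-tensor product and the dualizing complex $\omega$, and $h^!(\cE\otimes\omega)\simeq h^*\cE\otimes\omega$. If $h$ is proper, then $h_*$ is left adjoint to $h^!$. In that case the adjunction commutes with smooth pullback, and with direct image along a flat base change \cite[Section 3.4]{Gai}.

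\begin{lemma}\label{ff}
Let $h\colon\cX'\to\cX$ be proper and representable with $h_*\cO_{\cX'}\simeq\cO_\cX$. Then $h^!\colon\Indcoh\cX\to\Indcoh\cX'$ is fully faithful. Its image consists of the $\cF$ for which the unit $\cF\to h^!h_*\cF$ is an isomorphism.
\end{lemma}
\begin{proof}
For coherent $\cF$, Grothendieck duality identifies the counit $h_*h^!\cF\to\cF$ with $\mathcal{H}om(h_*\cO,\cF)\to\mathcal{H}om(\cO,\cF)$, which is an isomorphism. By continuity the counit is always an isomorphism.
\end{proof}

\section{Preliminaries on spherical stacks}\label{sec:spherical}

\subsection{Colored fans}
We refer to \cite{Kn,Per,Tim} for spherical varieties. Quotient stacks of horospherical varieties are studied in \cite{JLT,Mon}.

Fix a Borel subgroup $B\subset G$ and a point of the open $B$-orbit of $\hX$. For $m\in\hM$, let $\varphi_m$ be the rational $B$-eigenfunction of weight $m$ with value $1$ at that point. The \emph{colors} are the $B$-stable prime divisors of $G/\hat H$. We write $\cD$ for the set of colors and do not distinguish a color from its closure. Define $\hat\rho(D)\in\hN$ by $\la m,\hat\rho(D)\ra=\operatorname{ord}_D\varphi_m$, and put $\rho:=\beta\circ\hat\rho$. Let $P$ be the stabilizer of the open $B$-orbit and $P_u$ its unipotent radical. We put $T:=\Spec\bC[M]$ and $\hat T:=\Spec\bC[\hM]$. The symbol $\Int$ denotes the relative interior.

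A colored cone $(\hsigma,\cD_\sigma)\in\hSigma$ corresponds to an orbit $O_\sigma\subset\hX$, and $\cD_\sigma$ is the set of colors containing $O_\sigma$. Let $\hX_\sigma$ be the open $G$-stable subset whose only closed orbit is $O_\sigma$. The variety $\hX$ is \emph{toroidal} if every $\cD_\sigma$ is empty.

\begin{proposition}\label{facts}
\begin{enumerate}
\item \textup{(\cite{Kn,Br89})} The colors outside $\cD_\sigma$ are Cartier on $\hX_\sigma$. Their complement $\hX_\sigma^\circ$ is affine and meets every orbit of $\hX_\sigma$. The function $\varphi_m$ is regular on $\hX_\sigma^\circ$ exactly when $m\in\hsigma^\vee$, and it then vanishes on $O_\sigma$ exactly when $m\notin\hsigma^\perp$. The invariant valuations with center $O_\sigma$ are those in $\Int\hsigma$.
\item \textup{(\cite[Corollary 1.7]{Kn})} Let $s\neq0$ be a regular function on the open $B$-orbit and $w$ an invariant valuation. There is $m\in\hM$ with $w(\varphi_m)=w(s)$ such that $v(\varphi_m)\geq v(s)$ whenever $v$ is an invariant valuation or the order along a color.
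\item \textup{(\cite{BP}, \cite[Section 29]{Tim})} If $\hX$ is toroidal, the functions $\varphi_m$ make the complement of all colors a $P_u$-torsor over the toric variety $X_{\hSigma}$.
\item \textup{(\cite{BP,Kn})} The group $N_G(\hat H)/\hat H$ embeds in $\hat T$ through its action on the functions $\varphi_m$. Its cocharacters span $\hat V\cap(-\hat V)$.
\item \textup{(\cite{Br90}, \cite[Section 2.3]{Per})} If $h$ is a proper equivariant morphism of spherical varieties and $\cL$ is a globally generated line bundle on its source, then $R^ih_*\cL=0$ for $i>0$.
\end{enumerate}
\end{proposition}

By (iv), we have $G_\beta\cong\ker(\hat T\to T)$ and $\hat V=\beta_\bR^{-1}(V)$. For a rational cone $\htau$ on which $\beta_\bR$ is injective, with image $\tau$, we set
\begin{equation}
M_\tau:=\{\chi\in M_\bR\mid\la\chi,\beta(u)\ra\in\bZ\text{ for all }u\in\hN\cap\operatorname{span}\htau\}.
\end{equation}
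This is a locally finite union of translates of $\tau^\perp$. Restriction of linear forms to $\htau\cong\tau$ gives a surjection $\hM\to M_\tau/\tau^\perp$.

The faces of the cones $\hsigma\cap\hat V$ form a fan $\hSigma^\flat$ without colors, whose image we call $\Sigma^\flat$. It defines the decoloration $\hX^\flat\to\hX$. This morphism is proper and birational, and it is an isomorphism over $\hX_\sigma$ whenever $\cD_\sigma=\varnothing$. We write $\cX^\flat$ and $\cX_\sigma$ for the quotients of $\hX^\flat$ and $\hX_\sigma$ by $G_\beta$, and set
\begin{equation}
\Lambda_\Sigma:=\bigcup_{\tau\in\Sigma^\flat}M_\tau\times(-\tau)\subset M_\bR\times N_\bR=T^*M_\bR.
\end{equation}
This set is $M$-invariant, so we may also regard it as a subset of $T^*T^n$. A point of $\Lambda_\Sigma$ is \emph{generic} if it lies in exactly one of the sets $M_\tau\times(-\tau)$.

\subsection{The base}
Put $H':=HN_G(H)^\circ$. By Proposition \ref{facts} (iv) for $G/H$, the weight lattice of $G/H'$ is $M\cap(V\cap-V)^\perp$, and its valuation cone $V/(V\cap-V)$ is strictly convex. Let $Y$ be the toroidal embedding of $G/H'$ given by this cone. It is a projective variety, possibly singular. It also appears in \cite{AKP}, as the base for a description of spherical varieties by divisorial fans.

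Since $G_\beta\subset B$ and $H'/H$ is connected, the colors of $G/\hat H$ are exactly the preimages of the colors of $G/H'$. By Proposition \ref{facts} (i), all colors are Cartier on $Y$. For $m\in M$, set
\begin{equation}
L_m:=\cO_Y\Big(\sum_{D\in\cD}\la m,\rho(D)\ra D\Big).
\end{equation}
For $m\in V^\vee\cap M$, the function $\varphi_m$ descends to $Y$ and has no poles along the boundary. It therefore defines a map $\varphi_m\colon L_m\to\cO_Y$.

Let $\cA_V:=[\Spec\bC[V^\vee\cap M]/T]$. On this and similar stacks, $\cO(m)$ is the line bundle given by the free graded module on a generator of degree $m$. The line bundles $L_m$ and the maps $\varphi_m$ define a morphism $b\colon Y\to\cA_V$ with $b^*\cO(m)=L_m$.

Now suppose that $\hX$ is toroidal, and put $\cA_\Sigma:=[X_{\hSigma}/\hat T]$. All cones of $\Sigma$ lie in $V$, so there are morphisms $q\colon\cX\to Y$ and $\cA_\Sigma\to\cA_V$. No color of $Y$ contains an orbit, so $q^*D=D$ for every color. The boundary part of the divisor of $\varphi_m$ has the $G$-stable invertible fractional ideal
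\begin{equation}\label{eq:aO}
\varphi_m\cdot\cO_{\hX}\Big(\sum_{D\in\cD}\la m,\hat\rho(D)\ra D\Big),\qquad m\in\hM.
\end{equation}
It is contained in $\cO$ on $\hX_\sigma$ when $m\in\hsigma^\vee$. These data define $a\colon\cX\to\cA_\Sigma$, with $a^*\cO(m)$ given by \eqref{eq:aO}.

\begin{lemma}\label{cartesian}
The morphism $b$ is smooth. If $\hX$ is toroidal, the following square is cartesian:
\begin{equation}
\xymatrix{\cX\ar[r]^-{a}\ar[d]_q&\cA_\Sigma\ar[d]\\ Y\ar[r]^-{b}&\cA_V.}
\end{equation}
\end{lemma}
\begin{proof}
For $m\in M$, multiplication by $\varphi_m$ identifies $q^*L_m$ with $a^*\cO(m)$. This makes the square commute.

Let $Y^\circ$ and $\hX^\circ$ be the complements of the colors, and put $U:=\Spec\bC[V^\vee\cap M]$. On $Y^\circ$, the morphism $b$ lifts to the map $Y^\circ\to U$ given by the $\varphi_m$. This map is a $P_u$-torsor by Proposition \ref{facts} (iii), so $b$ is smooth on $Y^\circ$. The map $\hX^\circ\to Y^\circ\times_UX_{\hSigma}$ is a morphism of $P_u$-torsors over $X_{\hSigma}$, hence an isomorphism. Since $U\times_{\cA_V}\cA_\Sigma=[X_{\hSigma}/G_\beta]$, the square is cartesian over $Y^\circ$.

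For $g\in G$ and $m\in M$, the ratio $(g\varphi_m)/\varphi_m$ is invariant under $H'/H$, and every invariant valuation vanishes on it. It is thus a rational function on $Y$ with divisor $\sum_D\la m,\rho(D)\ra(gD-D)$. These functions identify the square with its translate by $g$. The translates of $Y^\circ$ cover $Y$, and the lemma follows.
\end{proof}

Under Condition \ref{condition}, the toric stack $[X_{\hSigma^\flat}/G_\beta]$ is separated and Deligne--Mumford. By Lemma \ref{cartesian}, so is $\cX^\flat$. Thus $G_\beta$ acts properly on $\hX^\flat$, and therefore on $\hX$. Hence every spherical stack is a separated Deligne--Mumford stack.

\section{Preliminaries on the toric correspondence}\label{sec:toric}

Let $\Sh(M_\bR)$ be the category of all sheaves of complexes of vector spaces on $M_\bR$. It is symmetric monoidal under the convolution product $\star$. For a nonempty closed convex polyhedron $\Delta\subset M_\bR$, let
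\begin{equation}
\Theta(\Delta)\simeq\bC_{\Int\Delta}[\dim\Delta]
\end{equation}
be its dualizing complex, extended by zero. Then $\Theta$ is a symmetric monoidal functor from the poset of such polyhedra, under Minkowski sum, to $\Sh(M_\bR)$. We refer to \cite{BH} for the $\infty$-categorical constructions in this section.

Let $\Sigma$ be a fan without colors satisfying Condition \ref{condition}. For $\tau\in\Sigma$, let $\cA_\tau\subset\cA_\Sigma$ be the corresponding open substack. The category $\Qcoh\cA_\tau$ is the category of presheaves on the monoidal poset $\{\tau^\vee+\chi\}_{\chi\in M_\tau}$. Here $\tau^\vee+\chi$ corresponds to $\cO(m)$ for any $m\in\hM$ that agrees with $\chi$ on $\tau$, and we also write $\cO(\chi)$ for this line bundle. So $\Theta$ extends to a continuous symmetric monoidal functor $\kappa_\tau$ from $\Qcoh\cA_\tau$ to modules over the idempotent algebra $\Theta(\tau^\vee)$. These functors glue to
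\begin{equation}\label{eq:kappa}
\kappa\colon\Qcoh\cA_\Sigma\to\Sh(M_\bR),\qquad\kappa(\cQ):=\varprojlim_{\tau\in\Sigma}\kappa_\tau(\cQ|_{\cA_\tau}).
\end{equation}
The functor $\kappa$ is continuous, and it is symmetric monoidal as a functor to modules over the idempotent algebra $\kappa(\cO)$. It commutes with direct image from the open substack given by a subfan.

Let $\Sh_V\subset\Sh(M_\bR)$ be the category of modules over $\Theta(V^\vee)$. The same construction for the cone $V$ gives a symmetric monoidal functor $\Qcoh\cA_V\to\Sh_V$. The construction is natural for inclusions of cones. So if all cones of $\Sigma$ lie in $V$, then $\kappa$ is a $\Qcoh\cA_V$-linear functor to $\Sh_V$.

\begin{theorem}[\cite{FLTZ,FLTZ2,Kuw}]\label{toric}
Let $\hSigma'$ be a smooth refinement of $\hSigma$, and let $g_0\colon\cA_{\Sigma'}\to\cA_\Sigma$ be the induced morphism.
\begin{enumerate}
\item We have $\kappa\circ g_0^*\simeq\kappa$.
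\item The functor $\kappa$ is an equivalence from $\Qcoh\cA_{\Sigma'}$ to the category $\Sh_{\Lambda_{\Sigma'}}(M_\bR)$ of sheaves with microsupport in $\Lambda_{\Sigma'}$.
\item For $\cQ\in\Qcoh\cA_{\Sigma'}$, we have $\musupp(\kappa(\cQ))\subset\Lambda_\Sigma$ if and only if $\cQ\otimes\omega$ lies in $g_0^!\Indcoh\cA_\Sigma$.
\end{enumerate}
\end{theorem}

Part (i) is the functoriality of \cite{FLTZ,FLTZ2}. Parts (ii) and (iii) are the equivariant forms of \cite[Theorem 1.3]{Kuw} and of the fact that the equivalences there take $!$-pullback along a smooth refinement to the inclusion of sheaf categories \cite[Lemma 12.5 and Remark 12.12]{Kuw}. We explain how to pass from one form to the other.

Let $u\colon[X_{\hSigma'}/G_\beta]\to\cA_{\Sigma'}$ and $p\colon M_\bR\to T^n$ be the projections. The nonequivariant equivalence $\bar\kappa$ satisfies $\bar\kappa u^*\simeq p_!\kappa$ and $p^{-1}\bar\kappa\simeq\kappa u_*$. By adjunction, $\kappa$ is an isomorphism on mapping complexes whose target is in the image of $u_*$. Every $\cQ$ is a retract of $u_*u^*\cQ$, so $\kappa$ is fully faithful. Every sheaf $F$ is a retract of $p^{-1}p_!F$, which is the sum of the $M$-translates of $F$. This gives essential surjectivity in (ii). It also shows that the first condition in (iii) can be tested after applying $p_!$. By Lemma \ref{ff}, the second can be tested after applying the conservative functor $u^*$.

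\section{The coherent-constructible correspondence}\label{sec:ccc}

The graph $(b,\mathrm{id})\colon Y\to\cA_V\times Y$ is affine, because $\cA_V$ has affine diagonal. Let $\cB$ be the direct image of $\cO_Y$ under it. This is a commutative algebra in $\Qcoh\cA_V\otimes\Qcoh Y$.

\begin{definition}
We set
\begin{equation}
\Sh(T^n;Y):=\Mod_\cB(\Sh_V\otimes\Qcoh Y)\simeq\Sh_V\otimes_{\Qcoh\cA_V}\Qcoh Y.
\end{equation}
Its monoidal product is again denoted by $\star$, as is the action of $\Sh_V$ on it. For $F\in\Sh_V$ and $\cM\in\Qcoh Y$, we write $F\boxtimes\cM$ for the free $\cB$-module on their exterior product.
\end{definition}

An object $F$ has an underlying sheaf on $M_\bR$ with values in $\Qcoh Y$. Stalks and microlocal stalks of $F$ are those of this sheaf. For $A\in\perf Y$, applying $\hom(A,-)$ to its values gives an ordinary sheaf $F_A\in\Sh(M_\bR)$. We define $\musupp(F)$ as the closure of $\bigcup_A\musupp(F_A)$.

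The module structure provides isomorphisms $F_{y-m}\simeq F_y\otimes L_m$ for $m\in M$. So $F$ is a sheaf on $T^n$ with coefficients in a local system of categories, which explains the notation. If $V=N_\bR$, there are no further data, and we recover the twisted sheaves of \cite{HS}. If moreover $Y$ is a point, we recover $\Sh(T^n)$. In general, an object of $\Sh_V$ has continuation maps $F_{y-m}\to F_y$ for $m\in V^\vee$. For $m\in V^\vee\cap M$, the module structure identifies them with $\varphi_m\colon F_y\otimes L_m\to F_y$. This is the rule that defines parabolic sheaves in logarithmic geometry; compare \cite{BV,Va}.

We next define the condition imposed by the colors. For $0\neq\sigma\in\Sigma$, let $\Delta_\sigma$ be the convex hull of $(M_\sigma\cap\sigma^\vee)\setminus\sigma^\perp$. It is a polyhedron with recession cone $\sigma^\vee$. Set
\begin{equation}
\Pi_\sigma:=\Cone\big(\Theta(\Delta_\sigma+V^\vee)\to\Theta(\sigma^\vee+V^\vee)\big)\simeq\bC_{\Int(\sigma^\vee+V^\vee)\setminus\Int(\Delta_\sigma+V^\vee)}[n],
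\end{equation}
and let $\Pi_{\sigma,\chi}$ be its translate by $\chi$. A pair $(\chi,\cL)$ is \emph{$\sigma$-admissible} if $\chi\in M_\sigma$ and $\cL=\cO_Y(\sum_Dn_DD)$ for integers $n_D$ with
\begin{equation}
n_D=-\la\chi,\rho(D)\ra\quad\text{for all }D\in\cD_\sigma.
\end{equation}
In other words, one may twist freely by the colors that $\sigma$ does not carry, and only by those.

\begin{definition}\label{def:colored}
The category $\lSh_\Sigma(T^n;Y)$ is the full subcategory of $F\in\Sh(T^n;Y)$ such that
\begin{enumerate}
\item $\musupp(F)\subset\Lambda_\Sigma$, and
\item for every $\sigma\in\Sigma$ with $\cD_\sigma\neq\varnothing$,
\begin{equation}\label{eq:colored}
F\star\Pi_\sigma\in\big\la\,\Pi_{\sigma,\chi}\boxtimes\cL\ \big|\ (\chi,\cL)\text{ is $\sigma$-admissible}\,\big\ra.
\end{equation}
\end{enumerate}
\end{definition}

Condition \eqref{eq:colored} concerns only the codirections in $-\Int\sigma$; see Remark \ref{microlocal}.

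\begin{theorem}\label{main}
There is an equivalence of $\infty$-categories
\begin{equation}
K_\Sigma\colon\Indcoh\cX\xrightarrow{\ \simeq\ }\lSh_\Sigma(T^n;Y)
\end{equation}
which takes the $!$-tensor product to $\star$. It restricts to $\Coh\cX\simeq\wSh_\Sigma(T^n;Y)$.
\end{theorem}

\begin{example}
In (i) and (ii) we use Theorem \ref{thm:horo}.
\begin{enumerate}
\item Let $X=\Spec\bigoplus_{k\geq0}H^0(G/P,L^k)$ for an ample line bundle $L$. Its colored fan is a ray carrying all colors. Thus $\Indcoh X$ is the category of sheaves on a circle with values in $\Qcoh(G/P)$, twisted by $L$, which have one singular codirection, where the microlocal stalk is a sum of shifts of $\cO$.
\item For $2\leq k\leq d-1$, the Grassmannian $\mathrm{Gr}(k,d+1)$ is horospherical of rank one under $\mathrm{GL}_d$, with $Y=\mathrm{Fl}(k-1,k;d)$. The sheaves live on a circle and have two opposite singular codirections at one point. One microlocal stalk must come from $\mathrm{Gr}(k-1,d)$ and the other from $\mathrm{Gr}(k,d)$.
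\item Let $X$ be the variety of $d\times e$ matrices of rank at most $n<\min(d,e)$, with $G=\mathrm{GL}_d\times\mathrm{GL}_e$. It is not horospherical for $n\geq2$, and $Y$ is the variety of complete collineations of rank $n$. Let $m_i$ be the weight of the leading $i\times i$ minor, with $m_0=0$. Take coordinates $y_0,\dots,y_{n-1}$ on $M_\bR$ for the basis formed by $m_1$ and the vectors $m_{i+1}-2m_i+m_{i-1}$, $1\leq i<n$. Then $\Lambda_\Sigma$ is the Lagrangian of the toric variety $\mathbb{A}^n$. For the orbit of matrices of rank $k<n$, the sheaf $\Pi_\sigma[-n]$ is the constant sheaf on $\{0<y_k\leq1,\ y_i>0\text{ for }i>k\}$.
\end{enumerate}
\end{example}

\begin{remark}\label{necessary}
For a non-toric spherical variety $X$, ordinary sheaves on $T^n$ cannot suffice. Indeed, let $\Lambda\subset T^*T^n$ be any closed conic subanalytic Lagrangian. Up to retracts, $\wSh_\Lambda(T^n)$ is a quotient of the category of perfect modules over the face poset of a triangulation of $T^n$. So its Rouquier dimension is at most $n$ (compare \cite{FH}). The Rouquier dimension of $\Coh X$ is at least $\dim X=n+\dim P_u$ \cite{Rou}, and $P_u$ is trivial only when $G$ acts through a torus.
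\end{remark}

\section{Toroidal case}\label{sec:toroidal}

Let $\hSigma'$ be a smooth refinement of $\hSigma^\flat$, let $\hX'$ be the corresponding smooth toroidal variety, and put $\cX':=[\hX'/G_\beta]$. We have proper birational representable morphisms
\begin{equation}
g\colon\cX'\to\cX^\flat,\qquad h\colon\cX'\to\cX.
\end{equation}
Both satisfy the hypothesis of Lemma \ref{ff}, by Proposition \ref{facts} (v). We use the letters $a$ and $q$ for the morphisms of Lemma \ref{cartesian} on both $\cX'$ and $\cX^\flat$.

\begin{proposition}\label{smoothcase}
There is a continuous fully faithful functor $\kappa^Y\colon\Qcoh\cX'\to\Sh(T^n;Y)$ which takes $\otimes$ to $\star$ and whose image consists of the objects with microsupport in $\Lambda_{\Sigma'}$. It satisfies
\begin{equation}\label{eq:formulas}
\kappa^Y(a^*\cQ\otimes q^*\cM)\simeq\kappa(\cQ)\boxtimes\cM,\qquad\kappa^Y(\cE)_A\simeq\kappa\big(a_*(\cE\otimes q^*A^\vee)\big).
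\end{equation}
It commutes with pullback along smooth refinements and with direct image from subfans.
\end{proposition}
\begin{proof}
Since $b$ is flat, the square in Lemma \ref{cartesian} is cartesian in the derived sense. So $(a,q)\colon\cX'\to\cA_{\Sigma'}\times Y$ is the derived base change of the graph of $b$. It is therefore affine, and
\begin{equation}\label{eq:modules}
\Qcoh\cX'\simeq\Mod_\cB(\Qcoh\cA_{\Sigma'}\otimes\Qcoh Y).
\end{equation}
For a presentable category $\cC$, the category $\cC\otimes\Qcoh Y$ is the category of exact $\bC$-linear functors $(\perf Y)^{\mathrm{op}}\to\cC$. By Theorem \ref{toric} (ii), the functor $\kappa\otimes\mathrm{id}$ is thus fully faithful, and its image consists of the $F$ with $\musupp(F_A)\subset\Lambda_{\Sigma'}$ for all $A$. It is linear over $\Qcoh\cA_V\otimes\Qcoh Y$, so it induces the required functor on $\cB$-modules. The formulas \eqref{eq:formulas} say that this functor commutes with taking free modules and underlying objects. The remaining properties are inherited from $\kappa$.
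\end{proof}

\begin{proposition}\label{toroidal}
For $\cE\in\Qcoh\cX'$, we have $\musupp(\kappa^Y(\cE))\subset\Lambda_\Sigma$ if and only if $\cE\otimes\omega_{\cX'}$ lies in $g^!\Indcoh\cX^\flat$.
\end{proposition}
\begin{proof}
Put $\cF:=\cE\otimes\omega_{\cX'}$, and let $g_0\colon\cA_{\Sigma'}\to\cA_{\Sigma^\flat}$ be the toric morphism. Since $b$ is smooth, $\omega_{\cX'}$ is the tensor product of $a^*\omega_{\cA_{\Sigma'}}$ with the pullback of a shifted line bundle on $Y$. By \eqref{eq:formulas} and Theorem \ref{toric} (iii), the microsupport condition therefore holds if and only if $a_*(\cF\otimes q^*A^\vee)$ lies in the image of $g_0^!$ for every $A\in\perf Y$.

By Lemma \ref{cartesian}, $g$ is the base change of $g_0$ along the smooth morphism $\cX^\flat\to\cA_{\Sigma^\flat}$. Hence $a_*(-\otimes q^*A^\vee)$ takes the unit $\cF\to g^!g_*\cF$ to the unit of $(g_{0*},g_0^!)$ at $a_*(\cF\otimes q^*A^\vee)$. By \eqref{eq:modules}, these functors are jointly conservative as $A$ varies. Lemma \ref{ff} now gives the result.
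\end{proof}

\section{Descent along a contraction}\label{sec:descent}

No group acts in this section. Let $R$ be a finitely generated $\bC$-algebra and $I\subset R$ an ideal such that $S:=R/I$ is smooth. Let $h\colon W\to\Spec R$ be a projective morphism from a smooth variety.

\begin{condition}\label{condition2}
\begin{enumerate}
\item The ideal $J:=I\cdot\cO_W$ defines an effective Cartier divisor $i\colon Z\to W$, and $\pi\colon Z\to\Spec S$ is flat.
\item We have $H^0(W,\cO_W)=R$, $H^0(W,J)=I$, and $H^k(W,J^j)=0$ for $k>0$ and $j\geq0$.
\end{enumerate}
\end{condition}

\begin{proposition}\label{descent}
Assume Condition \ref{condition2}. Let $\cE\in\Qcoh W$ vanish on $W\setminus Z$ and satisfy $\cE\otimes\cO_Z\in\la\cO_Z\ra$ in $\Qcoh W$. If $h_*(\cE\otimes\omega_W)\simeq0$ in $\Indcoh(\Spec R)$, then $\cE\simeq0$.
\end{proposition}

We prove two lemmas first, both under Condition \ref{condition2}. Since $\pi$ is flat and proper, the sections of a line bundle on $Z$ without higher cohomology form a finite projective $S$-module. We use this in both proofs.

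\begin{lemma}\label{constant}
If $\cE\otimes\cO_Z\in\la\cO_Z\ra$ in $\Qcoh W$, then the counit $\pi^*\pi_*i^*\cE\to i^*\cE$ is an isomorphism in $\Qcoh Z$.
\end{lemma}
\begin{proof}
Let $C$ be the cone of the counit, and let $\cH$ be an ample line bundle on $W$. It is enough to show $\pi_*(C\otimes i^*\cH^k)\simeq0$ for all large $k$.

Fix $k$ such that $\cH^k$ and $\cH^k\otimes J$ have no higher cohomology. Then $\pi_*i^*\cH^k$ is a finite projective $S$-module and a quotient of $H^0(W,\cH^k)$. The desired vanishing is local on $\Spec R$, and the hypothesis on $\cE$ survives localization. So we may assume that this module is free of some rank $r$. Lift a basis to a map $\cO_W^{\oplus r}\to\cH^k$, and let $A$ be its cone.

The continuous functor $\Gamma(W,A\otimes-)$ kills $\cO_Z$, because $\pi_*\cO_Z\simeq S$. It therefore kills $\cE\otimes\cO_Z$. This means that
\[
\pi_*i^*\cE\otimes_S\pi_*i^*\cH^k\to\pi_*(i^*\cE\otimes i^*\cH^k)
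\]
is an isomorphism. By the projection formula, its cone is $\pi_*(C\otimes i^*\cH^k)$.
\end{proof}

\begin{lemma}\label{tower}
There is a tower $\cdots\to Q_2\to Q_1\to Q_0=\cO_Z$ in $\Coh W$ with the following properties.
\begin{enumerate}
\item For $j>0$, the fiber of $Q_j\to Q_{j-1}$ is $i_*C_j$ for some $C_j\in\perf Z$ with $\pi_*C_j\simeq0$.
\item If $\cF\in\Qcoh W$ vanishes on $W\setminus Z$, then
\begin{equation}\label{eq:tower}
\colim_j\hom_W(Q_j,\cF)\simeq\hom_{\Indcoh(\Spec R)}(S,h_*\cF).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Put $J^j:=\cO_W$ for $j\leq0$, and filter $R$ by $I_j:=H^0(W,J^j)$. Since $h$ is proper, $\bigoplus_{j\geq0}I_j$ is finite over $\bigoplus_{j\geq0}I^j$. So the Rees algebra $\bigoplus_{j\in\bZ}I_j$ is noetherian. Condition \ref{condition2} gives
\begin{equation}\label{eq:gr}
\pi_*(J^j/J^{j+1})\simeq I_j/I_{j+1}=\gr^jR.
\end{equation}
Thus $\gr R$ is nonnegatively graded, $\gr^0R=S$, and each $\gr^jR$ is finite projective over $S$.

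Filter $S$ by $\Fil^0S=S$ and $\Fil^1S=0$. Resolve its Rees module by finite free graded modules over the Rees algebra. This gives a free resolution $P_\bullet\to S$ over $R$, with
\[
P_p=\bigoplus_\alpha Re_\alpha\ \text{ of finite rank},\qquad\Fil^jP_p=\bigoplus_\alpha I_{j-d_\alpha}e_\alpha,
\]
such that $\gr P_\bullet$ resolves $S$ over $\gr R$. Every module that occurs equals its own $\Fil^0$, so we can take all $d_\alpha\geq0$.

The coefficient of $e_\gamma$ in the differential of $e_\alpha$ is a section of $J^{d_\alpha-d_\gamma}$. Hence the subsheaves $\Fil^j:=\bigoplus_\alpha J^{j-d_\alpha}e_\alpha$ form subcomplexes of $h^*P_\bullet$, and $\Fil^0=h^*P_\bullet$. Set
\[
Q_j:=h^*P_\bullet/\Fil^{j+1},\qquad C_j:=\Fil^j/\Fil^{j+1}.
\]
Then $C_j$ is a complex of $\cO_Z$-modules. It is the part of degree $j$ of the derived tensor product $S\otimes_{\gr R}\bigoplus_{k\geq0}J^k/J^{k+1}$. Computing this product by the normalized bar resolution over $S$, we represent $C_j$ by a complex whose term in homological degree $p$ is
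\[
\bigoplus_{\substack{j_1+\dots+j_p+k=j\\ j_1,\dots,j_p\geq1,\ k\geq0}}\gr^{j_1}R\otimes_S\cdots\otimes_S\gr^{j_p}R\otimes_SJ^k/J^{k+1}.
\]
These terms are vector bundles on $Z$ and vanish for $p>j$. So $C_j$ is perfect, $C_0\simeq\cO_Z$, and $Q_j\in\Coh W$. By \eqref{eq:gr}, $\pi_*C_j$ is the part of degree $j$ of $S\otimes_{\gr R}\gr R=S$. This proves (i).

Both sides of \eqref{eq:tower} are continuous in $\cF$, because $Q_j$ and $S$ are compact. The category of complexes vanishing on $W\setminus Z$ is the ind-completion of its coherent objects. It therefore suffices to give a natural isomorphism for coherent $\cF$.

For such $\cF$, the right hand side is $\hom_W(h^*P_\bullet,\cF)$, and the maps $h^*P_\bullet\to Q_j$ give a natural map to it from the left hand side. On the summand belonging to one basis vector $e_\alpha$, this is the isomorphism
\[
\colim_k\hom_W(\cO_W/J^k,\cF)\simeq\Gamma_Z(W,\cF)\simeq\Gamma(W,\cF).
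\]
If $\cF$ lies in degrees $\geq c$, then so does $\hom_W(\cM,\cF)$ for every sheaf $\cM$. Hence a given cohomology group of either side involves only finitely many $P_p$, independently of $j$. So the natural map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Put $\cF:=\cE\otimes\omega_W$. In this paragraph, $i^!$ and $\pi^!$ are the right adjoints of the direct images on quasi-coherent sheaves. Put $\cM:=\pi_*i^*\cE\otimes\omega_S$. By Lemma \ref{constant} and the flatness of $\pi$, we have $i^!\cF\simeq i^*\cE\otimes\omega_Z\simeq\pi^!\cM$. Hence
\[
\hom_W(i_*C,\cF)\simeq\hom_S(\pi_*C,\cM)\quad\text{for }C\in\perf Z.
\]
By Lemma \ref{tower} (i), all transition maps in \eqref{eq:tower} are isomorphisms, and the colimit is $\hom_W(\cO_Z,\cF)\simeq\cM$. As $h_*\cF\simeq0$, we get $\cM\simeq0$, and so $i^*\cE\simeq0$.

A local equation of $Z$ thus acts invertibly on the cohomology sheaves of $\cE$. It also acts locally nilpotently, since $\cE$ vanishes off $Z$. Therefore $\cE\simeq0$.
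\end{proof}

\section{General case}\label{sec:general}

For $0\neq\sigma\in\Sigma$ and $w\in\hsigma$, set
\begin{equation}
\psi_\sigma(w):=\min_{\chi\in\Delta_\sigma}\la\chi,\beta_\bR(w)\ra=\min\{\la m,w\ra\mid m\in(\hM\cap\hsigma^\vee)\setminus\hsigma^\perp\}.
\end{equation}
From now on, $\hSigma'$ is a smooth projective refinement of $\hSigma^\flat$ such that each $\psi_\sigma$ is linear on each cone of $\hSigma'$ contained in $\hsigma$. One obtains such a refinement by cutting with finitely many rational hyperplanes and then making star subdivisions.

Put $\hX'_\sigma:=h^{-1}(\hX_\sigma)$, and let $j\colon\cX'_\sigma\to\cX'$ be the corresponding open substack. It is given by the subfan of $\Sigma'$ with support $\sigma\cap V$. The morphism $\hX'_\sigma\to\hX_\sigma$ is projective. Indeed, it is proper, and $\hX'_\sigma$ is projective over the simple embedding with cone $\hsigma\cap\hat V$, which is quasi-projective.

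Let $Z_\sigma\subset\hX'_\sigma$ be the $G$-stable divisor with multiplicity $\psi_\sigma(u)$ along the boundary divisor of each primitive ray generator $u$. We use the same symbol for its quotient by $G_\beta$.

\begin{lemma}\label{exceptional}
The divisor $Z_\sigma$ is the scheme-theoretic preimage of $O_\sigma$. Over every affine open subset of $\hX_\sigma$, the morphism $h$ and the ideal $I$ of $O_\sigma$ satisfy Condition \ref{condition2}.
\end{lemma}
\begin{proof}
The ideals $I\cdot\cO$ and $\cO(-Z_\sigma)$ are $G$-stable, so we may compare them on the complement of the colors in $\hX'_\sigma$. This complement maps into $\hX_\sigma^\circ$, since the colors outside $\cD_\sigma$ are Cartier on $\hX_\sigma$ and contain none of its orbits.

On a cone $\htau\subset\hsigma$ of $\hSigma'$, the function $\psi_\sigma$ equals some $m\in(\hM\cap\hsigma^\vee)\setminus\hsigma^\perp$. By Proposition \ref{facts} (i), $\varphi_m$ is a section of $I$ on $\hX_\sigma^\circ$. It generates $\cO(-Z_\sigma)$ on the chart of $\htau$. Hence $\cO(-Z_\sigma)\subset I\cdot\cO$.

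Conversely, let $s\neq0$ be a section of $I$ on $\hX_\sigma^\circ$, and let $u\in\hsigma$ be a ray generator of $\hSigma'$. Choose $m$ as in Proposition \ref{facts} (ii) for $w=u$. Then $\varphi_m$ is regular on $\hX_\sigma^\circ$, and it is positive for the invariant valuations with center $O_\sigma$. So $m\in\hsigma^\vee\setminus\hsigma^\perp$, and $u(s)=\la m,u\ra\geq\psi_\sigma(u)$. This proves $I\cdot\cO=\cO(-Z_\sigma)$.

The morphism $Z_\sigma\to O_\sigma$ is flat by generic flatness and homogeneity. We have $R^0h_*\cO=\cO$ by normality, and $R^0h_*\cO(-Z_\sigma)=I$ because $I$ is radical. For $k\geq0$, the line bundle $\cO(-kZ_\sigma)=I^k\cdot\cO$ becomes globally generated after twisting by the pullback of a sufficiently ample line bundle on $\hX_\sigma$. Its higher direct images vanish by Proposition \ref{facts} (v) and the projection formula.
\end{proof}

Let $\cS_\sigma$ be the set of line bundles on $\cX_\sigma$ obtained from the bundles $\cO(\sum_{D\notin\cD_\sigma}n_DD)$ by twisting with characters of $G_\beta$. The $G$-translates of $\sum_{D\notin\cD_\sigma}D$ are linearly equivalent, and their complements form an affine cover of $\hX_\sigma$. So this divisor is ample, and $\cS_\sigma$ generates $\Qcoh\cX_\sigma$.

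\begin{lemma}\label{translation}
For $\cE\in\Qcoh\cX'$, the object $\kappa^Y(\cE)$ satisfies \eqref{eq:colored} for $\sigma$ if and only if
\begin{equation}\label{eq:star}
j^*\cE\otimes\cO_{Z_\sigma}\in\big\la\,\cO_{Z_\sigma}\otimes h^*\cN\ \big|\ \cN\in\cS_\sigma\,\big\ra\quad\text{in }\Qcoh\cX'_\sigma.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:aO}, the bundle $a^*\cO(m)$ is $\cO(\sum_D\la m,\hat\rho(D)\ra D)$ twisted by the character by which $G_\beta$ acts on $\varphi_m$. Every character of $G_\beta$ arises in this way. Since $\hat\rho(\cD_\sigma)\subset\hsigma$, the bundles $h^*\cN$ with $\cN\in\cS_\sigma$ are exactly the bundles $a^*\cO(\chi)\otimes q^*\cL$ with $(\chi,\cL)$ $\sigma$-admissible.

The bundle $\cO(-Z_\sigma)$ is the pullback under $a$ of the toric line bundle which corresponds to $\Delta_\sigma+\tau^\vee$ on the chart of each $\tau\in\Sigma'$ with $\tau\subset\sigma$. By Theorem \ref{toric} (i), the limit of $\Theta(\tau^\vee)$ over these cones is $\Theta((\sigma\cap V)^\vee)=\Theta(\sigma^\vee+V^\vee)$. The limit is finite, so
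\[
\varprojlim_\tau\Theta(\Delta_\sigma+\tau^\vee)\simeq\Theta(\Delta_\sigma)\star\Theta(\sigma^\vee+V^\vee)\simeq\Theta(\Delta_\sigma+V^\vee).
\]
Under these identifications, $\cO(-Z_\sigma)\to\cO$ is induced by the inclusion of polyhedra. Twisting by $\cO(\chi)$ translates all polyhedra by $\chi$. Hence \eqref{eq:formulas} gives
\begin{align}
\kappa^Yj_*\big(\cO_{Z_\sigma}\otimes a^*\cO(\chi)\otimes q^*\cL\big)&\simeq\Pi_{\sigma,\chi}\boxtimes\cL,\\
\kappa^Yj_*\big(j^*\cE\otimes\cO_{Z_\sigma}\big)&\simeq\kappa^Y(\cE)\star\Pi_\sigma,\label{eq:probe}
\end{align}
where the second line uses the projection formula. The functor $\kappa^Yj_*$ is continuous and fully faithful, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define
\begin{equation}
K_\Sigma(\cF):=\kappa^Y(h^!\cF\otimes\omega_{\cX'}^{-1}).
\end{equation}
By Lemma \ref{ff} and Proposition \ref{smoothcase}, this functor is continuous and fully faithful, takes the $!$-tensor product to $\star$, and does not depend on $\hSigma'$. It remains to find its image.

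Let $\cC\subset\Qcoh\cX'$ be the full stable subcategory of those $\cE$ for which $\cE\otimes\omega$ lies in the image of $g^!$ and \eqref{eq:star} holds whenever $\cD_\sigma\neq\varnothing$. Since $\Lambda_\Sigma\subset\Lambda_{\Sigma'}$, Propositions \ref{smoothcase} and \ref{toroidal} and Lemma \ref{translation} show that $\kappa^Y(\cC)=\lSh_\Sigma(T^n;Y)$. We must show that $\cE\in\cC$ if and only if $\cE\otimes\omega$ lies in the image of $h^!$.

Suppose first that $\cE\otimes\omega\simeq h^!\cF$. This lies in the image of $g^!$, because $h$ factors through $g$. Fix $\sigma\neq0$. Consider the maps $i\colon Z_\sigma\to\cX'_\sigma$ and $\pi\colon Z_\sigma\to[O_\sigma/G_\beta]$ given by Lemma \ref{exceptional}. The object $i^!j^*(\cE\otimes\omega)$ lies in the image of $\pi^!$. The stack $[O_\sigma/G_\beta]$ is smooth and closed in $\cX_\sigma$, so its ind-coherent sheaves are generated by the twists of its dualizing complex by $\cS_\sigma$. Therefore
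\[
i_*i^!j^*(\cE\otimes\omega)\in\big\la\,i_*i^!\omega_{\cX'_\sigma}\otimes h^*\cN\ \big|\ \cN\in\cS_\sigma\,\big\ra.
\]
The functor $i_*i^!$ is the tensor product with $\cO_{Z_\sigma}(Z_\sigma)[-1]$. Cancelling the invertible factor $\omega(Z_\sigma)[-1]$ gives \eqref{eq:star}. Thus $\cE\in\cC$.

Conversely, let $\cE\in\cC$. Write the fiber of the unit $\cE\otimes\omega\to h^!h_*(\cE\otimes\omega)$ as $\cE_0\otimes\omega$. Then $\cE_0\in\cC$ by the previous paragraph, and $h_*(\cE_0\otimes\omega)\simeq0$ by Lemma \ref{ff}. Suppose that $\cE_0\neq0$, and choose a minimal $\sigma\in\Sigma$ such that $\cE_0$ is nonzero on $\cX'_\sigma$.

If $\cD_\sigma=\varnothing$, then $g=h$ over $\cX_\sigma$. So $\cE_0\otimes\omega\simeq g^!g_*(\cE_0\otimes\omega)$ vanishes on $\cX'_\sigma$, a contradiction.

If $\cD_\sigma\neq\varnothing$, minimality shows that $\cE_0$ vanishes on $\cX'_\sigma\setminus Z_\sigma$. Pull back to the preimage in $\hX'_\sigma$ of an affine open subset of $\hX_\sigma$. There every $h^*\cN$ is a summand of a trivial bundle, so \eqref{eq:star} gives $\cE_0\otimes\cO_{Z_\sigma}\in\la\cO_{Z_\sigma}\ra$. By Lemma \ref{exceptional} and Proposition \ref{descent}, $\cE_0$ vanishes on this preimage. So it vanishes on $\cX'_\sigma$, again a contradiction.

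Hence $\cE_0\simeq0$, and $K_\Sigma$ is an equivalence onto $\lSh_\Sigma(T^n;Y)$. The last assertion follows by taking compact objects.
\end{proof}

The gluing theorem \cite[Theorem 1.4]{Kuw} extends as well. Let $\Sigma(\sigma)$ be the colored fan consisting of the colored faces of $\sigma$.

\begin{corollary}
Under $K_\Sigma$, restriction to $\cX_\sigma$ becomes convolution with $\Theta(\sigma^\vee+V^\vee)$. These functors give an equivalence
\begin{equation}
\lSh_\Sigma(T^n;Y)\simeq\varprojlim_{\sigma\in\Sigma}\lSh_{\Sigma(\sigma)}(T^n;Y).
\end{equation}
\end{corollary}
\begin{proof}
As in the proof of Lemma \ref{translation}, we have $\kappa^Y(j_*j^*\cE)\simeq\kappa^Y(\cE)\star\Theta(\sigma^\vee+V^\vee)$. This gives the first assertion. The second is Zariski descent for $\Indcoh$.
\end{proof}

\begin{corollary}\label{perfect}
The functor $K_\Sigma(-\otimes\omega_\cX)$ is an equivalence $\perf_c\cX\simeq\cSh_\Sigma(T^n;Y)$. Moreover, $\wSh_\Sigma(T^n;Y)=\cSh_\Sigma(T^n;Y)$ if and only if $\cX$ is smooth and complete.
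\end{corollary}
\begin{proof}
We first show that $\kappa^Y(\cE)$ has coherent stalks if and only if $\cE\in\perf_c\cX'$. On $\Sh_{\Lambda_{\Sigma'}}(M_\bR)$, the stalk at $y$ preserves limits and colimits. So it is corepresented by $\kappa(\cQ_y)$ for some $\cQ_y\in\perf\cA_{\Sigma'}$, and the $\cQ_y$ generate $\Qcoh\cA_{\Sigma'}$. By \eqref{eq:formulas}, the stalk of $\kappa^Y(\cE)$ at $y$ is $q_*(\cE\otimes a^*\cQ_y^\vee)$. This is coherent if $\cE\in\perf_c\cX'$.

Suppose conversely that all stalks are coherent. By \eqref{eq:modules}, the objects $a^*\cQ_y\otimes q^*A$ split-generate $\perf\cX'$. Since $Y$ is proper, $\Gamma(\cX',\cE\otimes\cQ)$ has finite total dimension for every $\cQ\in\perf\cX'$. The stack $\cX'$ is smooth with finite diagonal. So the structure sheaf of the diagonal is perfect on $\cX'\times\cX'$, and it is split-generated by exterior products of perfect complexes. Applying the corresponding integral transforms to $\cE$ shows that $\cE$ is perfect.

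If the support of $\cE$ were not proper, it would receive a finite morphism $c$ from a smooth affine curve. Then $c^*\cE$ would have full support, while $\Gamma(c^*\cE)\simeq\Gamma(\cE\otimes c_*\cO)$ would be finite-dimensional. This is impossible, so $\cE\in\perf_c\cX'$.

It follows that $K_\Sigma(\cF)$ has coherent stalks if and only if $h^!\cF$ is coherent with proper support. This holds for $\cF\in\perf_c\cX\otimes\omega_\cX$. Conversely, if it holds, then $\cF\simeq h_*h^!\cF$ is coherent with proper support. Every closed point of $\hX$ lifts to the smooth variety $\hX'$, so the $!$-fibers of $\cF$ are bounded. Hence the Grothendieck dual $\mathfrak{D}\cF$ has bounded $*$-fibers and is perfect. Thus $\cF\simeq(\mathfrak{D}\cF)^\vee\otimes\omega_\cX$. Tensoring with $\omega_\cX$ is fully faithful on perfect complexes, and the first assertion follows.

The two sheaf categories therefore coincide if and only if $\Coh\cX=\perf_c\cX\otimes\omega_\cX$. After applying $\mathfrak{D}$, this reads $\Coh\cX=\perf_c\cX$, which holds exactly when $\cX$ is smooth and complete.
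\end{proof}

\begin{remark}\label{microlocal}
Suppose that $\musupp(F)\subset\Lambda_\Sigma$ and that $\musupp(F)$ does not meet $M_\bR\times(-\Int\sigma)$. Then $F\star\Pi_\sigma\simeq0$. Indeed, by involutivity \cite[Theorem 6.5.4]{KS}, each $\musupp(F_A)$ is a union of closures of connected components of the generic locus of $\Lambda_{\Sigma'}$. Each such closure is the product of a subset of $M_\tau$ with $-\tau$, for some $\tau\in\Sigma'$. So $\musupp(F)$ lies in the Lagrangian of the subfan of cones disjoint from $\Int\sigma$. By Proposition \ref{smoothcase}, $F$ comes from a direct image from an open substack disjoint from $Z_\sigma$, and \eqref{eq:probe} vanishes. Thus \eqref{eq:colored} depends only on the class of $F$ modulo such sheaves.
\end{remark}

\section{Horospherical case}\label{sec:horo}

Assume now that $V=N_\bR$. Then $Y=G/P$ and $\cA_V=BT$, and $\Sigma^\flat$ has the same cones as $\Sigma$. Let $r_\sigma\colon G/P\to G/P_\sigma$ be the projection from the Introduction. For $\chi\in M_\sigma$, set
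\begin{equation}
\cC_{\sigma,\chi}:=r_\sigma^*\Qcoh(G/P_\sigma)\otimes\cO\Big(-\sum_{D\in\cD_\sigma}\la\chi,\rho(D)\ra D\Big)\subset\Qcoh Y.
\end{equation}
The functor $r_\sigma^*$ is fully faithful, and line bundles generate $\Qcoh(G/P_\sigma)$. So $\cC_{\sigma,\chi}$ is generated by the $\cL$ for which $(\chi,\cL)$ is $\sigma$-admissible. It follows that
\begin{equation}\label{eq:nested}
\cC_{\sigma',\chi'}\subset\cC_{\sigma,\chi}\quad\text{if }\sigma\subset\sigma'\text{ and }\chi'\in M_{\sigma'}\cap(\chi+\sigma^\perp).
\end{equation}
Since $r_\sigma^*\perf(G/P_\sigma)$ is an admissible subcategory of $\perf Y$, the category $\cC_{\sigma,\chi}$ is the right orthogonal of a set of perfect complexes.

Let $F$ have microsupport in $\Lambda_\Sigma$. At a generic point $(y,-v)$ of $\Lambda_\Sigma$, it has a microlocal stalk $\mu_{y,-v}(F)\in\Qcoh Y$ \cite[Section 7.5]{KS}. Up to shift, this is well defined and locally constant in $(y,-v)$. It is a finite limit of stalks, so $\hom(A,\mu_{y,-v}(F))\simeq\mu_{y,-v}(F_A)$ for $A\in\perf Y$.

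\begin{theorem}\label{horo}
Let $F\in\Sh(T^n;G/P)$ satisfy $\musupp(F)\subset\Lambda_\Sigma$. Then $F\in\lSh_\Sigma(T^n;G/P)$ if and only if $\mu_{y,-v}(F)\in\cC_{\sigma,y}$ for every $\sigma\in\Sigma$ and every generic point $(y,-v)$ with $v\in\Int\sigma$.
\end{theorem}

The proof rests on the principle that restriction to a toric stratum is mirror to microlocalization; see \cite[Section 7.2]{GS}. Write $F=\kappa^Y(\cE)$. For $\sigma\neq0$, let $T_\sigma$ be the torus with character group $M_\sigma/\sigma^\perp$. By Lemma \ref{cartesian}, the stratum of $\cX^\flat$ belonging to $\sigma$ is
\[
O_\sigma^\flat:=Y\times_{BT}BT_\sigma.
\]
Lemma \ref{exceptional} applies to $\Sigma^\flat$, with the same divisor $Z_\sigma$. It gives a flat morphism $\pi\colon Z_\sigma\to O_\sigma^\flat$ with $\pi_*\cO\simeq\cO$.

By Proposition \ref{toroidal}, $\cE\otimes\omega$ is a $!$-pullback from $\cX^\flat$. Since $O_\sigma^\flat$ is smooth and $\omega_{Z_\sigma}$ is invertible, it follows that $\cE|_{Z_\sigma}\simeq\pi^*\cE_\sigma$ for some $\cE_\sigma\in\Qcoh O_\sigma^\flat$. For $\cM\in\Qcoh O_\sigma^\flat$ and $\chi\in M_\sigma$, define the weight component
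\[
\cM_\chi:=q_*(\cM\otimes a^*\cO(-\chi))\in\Qcoh Y.
\]

\begin{lemma}\label{weights}
Condition \eqref{eq:star} holds for $\sigma$ if and only if $(\cE_\sigma)_\chi\in\cC_{\sigma,\chi}$ for all $\chi\in M_\sigma$.
\end{lemma}
\begin{proof}
Let $(\chi',\cL)$ be $\sigma$-admissible. By base change from $BT_\sigma\to BT$, we have on $O_\sigma^\flat$
\begin{equation}\label{eq:weights}
\big(a^*\cO(\chi')\otimes q^*\cL\big)_\chi\simeq\bigoplus_{m\in M\cap(\chi'-\chi+\sigma^\perp)}L_m\otimes\cL.
\end{equation}
In each summand, a color $D\in\cD_\sigma$ has coefficient $-\la\chi,\rho(D)\ra$. So \eqref{eq:weights} lies in $\cC_{\sigma,\chi}$.

Suppose that \eqref{eq:star} holds, and apply the continuous functor $q_*(-\otimes a^*\cO(-\chi))$ on $\cX'_\sigma$. As $\pi_*\pi^*\simeq\mathrm{id}$, the object $j^*\cE\otimes\cO_{Z_\sigma}$ goes to $(\cE_\sigma)_\chi$, and the generators go to the objects \eqref{eq:weights}. So $(\cE_\sigma)_\chi\in\cC_{\sigma,\chi}$.

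For the converse, let $\cC\subset\Qcoh O_\sigma^\flat$ be generated by the bundles $a^*\cO(\chi')\otimes q^*\cL$ with $(\chi',\cL)$ $\sigma$-admissible. The morphism $e:=(a,q)\colon O_\sigma^\flat\to BT_\sigma\times Y$ is affine, and
\[
e^*e_*\cM\simeq\bigoplus_{\chi\in M_\sigma/\sigma^\perp}a^*\cO(\chi)\otimes q^*\cM_\chi.
\]
The hypothesis gives $e^*e_*\cE_\sigma\in\cC$, and \eqref{eq:weights} shows that $e^*e_*$ preserves $\cC$. The bar resolution expresses $\cE_\sigma$ as a colimit of the objects $(e^*e_*)^k\cE_\sigma$ with $k\geq1$. So $\cE_\sigma\in\cC$. Pulling back by $\pi$ and pushing forward to $\cX'_\sigma$ gives \eqref{eq:star}.
\end{proof}

\begin{lemma}\label{stalks}
Let $\sigma\neq0$, and suppose that \eqref{eq:star} holds for all cones strictly containing $\sigma$. Let $(y,-v)$ be a generic point with $v\in\Int\sigma$. Then $\mu_{y,-v}(F)\in\cC_{\sigma,y}$ if and only if $(\cE_\sigma)_y\in\cC_{\sigma,y}$.
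\end{lemma}
\begin{proof}
Choose $\tau\in\Sigma'$ with $\tau\subset\sigma$ and $\dim\tau=\dim\sigma=:k$. Then $M_\tau=M_\sigma$. Moving $(y,-v)$ in its component of the generic locus, we may assume that $v\in\Int\tau$ and that $(y,-v)$ is generic in $\Lambda_{\Sigma'}$. Let $A\in\perf Y$ be left orthogonal to $\cC_{\sigma,y}$. It suffices to prove that, up to shift,
\begin{equation}\label{eq:goal}
\mu_{y,-v}(F_A)\simeq\hom(A,(\cE_\sigma)_y).
\end{equation}

By \eqref{eq:formulas}, we have $F_A=\kappa(\cQ)$ with $\cQ:=a_*(\cE\otimes q^*A^\vee)$. Restrict $\cQ$ to the closure of the stratum of $\tau$ in $\cA_{\Sigma'}$. Let $\cQ'$ be the summand of weight $y$ for the generic stabilizer $T_\sigma$. By base change, the restriction of $\cQ'$ to the stratum of $\tau$ is $\hom(A,(\cE_\sigma)_y)$.

Let $\tau'\in\Sigma'$ strictly contain $\tau$. Then $\Int\tau'\subset\Int\sigma'$ for some $\sigma'\in\Sigma$ strictly containing $\sigma$. The stratum of $\tau'$ in $\cX'$ lies in $Z_{\sigma'}$, so $\cE$ restricts on it to the pullback of $\cE_{\sigma'}$. Hence the restriction of $\cQ'$ to the stratum of $\tau'$ is a sum of complexes $\hom(A,(\cE_{\sigma'})_{\chi'})$ with $\chi'\in M_{\sigma'}\cap(y+\sigma^\perp)$. These vanish by Lemma \ref{weights} and \eqref{eq:nested}. So $\cQ'$ restricts to zero on all boundary strata, and therefore on all boundary divisors.

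We now take the microlocal stalk of the finite limit \eqref{eq:kappa}, term by term. If $\tau'$ does not contain $\tau$, then $v\notin\tau'$, and the term of $\tau'$ contributes zero. If $\tau'\supset\tau$, let $u_1,\dots,u_d$ be the ray generators of $\hat\tau'$, the first $k$ of which span $\htau$. Put $z_i:=\la z,\beta(u_i)\ra$ for $z\in M_\bR$. On $\cA_{\tau'}$, the object $\cQ$ is a $\bZ^d$-graded complex of $\bC[x_1,\dots,x_d]$-modules. The stalk of its image under $\kappa_{\tau'}$ at $z$ is, up to the shift $[n]$, its component of degree $(\lceil z_i\rceil-1)_i$. The generization maps are the multiplications by the $x_i$. Indeed, this is clear for free modules, naturally in the module, and it extends by continuity.

The microlocal stalk of this term at $(y,-v)$ is thus, up to a shift independent of $\tau'$, the total cone of a $k$-cube of multiplications by $x_1,\dots,x_k$. In other words, it is the component of $\cQ'|_{\cA_{\tau'}}$ of degree
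\[
(y_1,\dots,y_k,\lceil y_{k+1}\rceil-1,\dots,\lceil y_d\rceil-1).
\]
The map to the term of $\tau$ is given by inverting $x_{k+1},\dots,x_d$. These variables already act invertibly on $\cQ'$, since $\cQ'$ restricts to zero on the boundary divisors. So the map is an isomorphism.

The diagram of microlocal stalks is therefore constant on $\{\tau'\mid\tau'\supset\tau\}$ and zero elsewhere. It is right Kan extended from this poset, which is contractible. Its limit is the term of $\tau$, and \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{horo}]
For cones without colors, neither side imposes a condition. Every cone containing a cone with colors has colors too. Every coset of $\sigma^\perp$ in $M_\sigma$ contains the base point $y$ of some generic point $(y,-v)$ with $v\in\Int\sigma$.

If $F\in\lSh_\Sigma(T^n;G/P)$, then \eqref{eq:star} holds for all cones with colors by Lemma \ref{translation}. Lemmas \ref{weights} and \ref{stalks} then give the condition on microlocal stalks. Conversely, assume that condition. The same two lemmas prove \eqref{eq:star} for all cones with colors, by descending induction on the dimension of the cone. By Lemma \ref{translation}, $F\in\lSh_\Sigma(T^n;G/P)$.
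\end{proof}

\end{document}
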